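# Lehmer's problem in large weight: congruences, exponential range, extension and applications

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lehmer's conjecture on the 24th power of the Euler product is the weight 12 case of the problem of deciding which Poincaré series $P_{k,m}$ vanish identically. Rankin proved in 1980 that $P_{k,m}\ne0$ for $m\le k^{2-\varepsilon}$ and large $k$. We prove this for all $m\le\exp(k/(200\log\log\log k))$, and for all primes $m\le e^{(1/2-\varepsilon)k}$. The proof uses Ramanujan-type congruences modulo many primes at once. We extend the result to the linear independence of several Poincaré series, and give applications to Hecke eigenforms and to central values of $L$-functions.

## 1. Introduction

Write
$$\prod_{m\ge1}(1-q^m)^s=\sum_{n\ge0}f_n(s)q^n. \tag{1.1}$$
The Nekrasov–Okounkov formula [NO06] expresses $f_n(s)$ in terms of hook lengths. Han [Ha10] deduced from it that $f_n(s)\ne0$ for $s>n^2-1$, improving a theorem of Kostant [Ko04]. Heim and Neuhauser [HN21] lowered the threshold to $10n$. Behind these results stands Lehmer's conjecture [Le47] that $f_n(24)$ never vanishes. They measure how large the index may be, compared with the exponent, before a zero can occur.

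Up to a power of $q$, the series (1.1) with $s=24r$ is a cusp form of weight $12r$. We study the same question for the whole space of cusp forms of weight $k$: can all of them have a zero $m$-th coefficient? Equivalently, can the Poincaré series $P_{k,m}$ vanish identically? This is a classical open problem [Iw97, §3.3], and for $k=12$ it is Lehmer's. Rankin [Ra80] excluded vanishing for $m\le k^{2-\varepsilon}$, and Mozzochi [Mo89] and Kimmel [Ki24] treated higher level. To our knowledge, indices much larger than $k^2$ have been reached only on average, by Carmichael and Kimmel [CK25].

Our results are of four kinds.

(1) We show that if $P_{k,m}$ vanishes, then many primes below $k$ divide one and the same integer, of size about $m^2$.

(2) We deduce that $P_{k,m}\ne0$ in an almost exponential range of $m$, and in an exponential range when $m$ is prime.

(3) We extend this to the linear independence of Poincaré series with arbitrary indices. Lehmer's problem for $f_n(24r)$ is the extreme case of that question (Proposition 5.1).

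(4) We give applications to the coefficients of Hecke eigenforms and to the central values of quadratic twists of very large conductor.

The congruences we use are classical [Se73, Sw73], and Lehmer already used their weight 12 cases. The new point is that their number grows with the weight while their consequences accumulate on a single integer.

We use the standard notation for modular forms [Iw97]. The weight $k$ is even, and $M_k$ and $S_k$ are the spaces of modular forms and cusp forms for $\Gamma=SL_2(\mathbb Z)$. We put $q=e^{2\pi iz}$ and $\Delta=q\prod(1-q^m)^{24}$. The coefficient of $q^n$ in $g$ is $a_n(g)$. An *eigenform* is a Hecke eigenform $g\in S_k$ with $a_1(g)=1$. We write $\sigma_b(n)=\sum_{d\mid n}d^b$ and $\sigma=\sigma_1$. The letters $p$ and $\ell$ denote primes. All implied constants are absolute.

For $m\ge1$ the Poincaré series
$$P_{k,m}(z)=\sum_{\gamma=\left(\begin{smallmatrix}*&*\\c&d\end{smallmatrix}\right)\in\Gamma_\infty\backslash\Gamma}(cz+d)^{-k}e^{2\pi im\gamma z}$$
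lies in $S_k$ and satisfies Petersson's formula
$$\langle g,P_{k,m}\rangle=\frac{(k-2)!}{(4\pi m)^{k-1}}\,a_m(g)\qquad(g\in S_k). \tag{1.2}$$
So $P_{k,m}=0$ if and only if the linear form $a_m$ vanishes on $S_k$. More generally, some Poincaré series are linearly independent if and only if the corresponding linear forms are.

*Definition 1.1.* Let $t\ge1$. A prime $\ell\ge5$ is *$(k,t)$-admissible* if (i) $t(\ell+1)\le k-4$, and (ii) $\ell-1$ does not divide $k-2t$. It is *$(k,t)$-good* if moreover (iii) $\gcd(\ell-1,\,k-1-2t)=1$.

**Theorem 1.1.** *Suppose that $P_{k,m}=0$. Then every $(k,t)$-admissible prime divides $m\,\sigma_{k-1-2t}(m)$, and every $(k,t)$-good prime divides $m\,\sigma(m)$.*

The integer $m\sigma(m)$ depends on neither $k$ nor $t$. Counting good primes leads to our main result, proved in Section 3.

**Theorem 1.2.** *For every sufficiently large even $k$, we have $P_{k,m}\ne0$ for all*
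$$1\le m\le\exp\Bigl(\frac{k}{200\log\log\log k}\Bigr). \tag{1.3}$$

**Theorem 1.3.** *Let $\varepsilon>0$ and let $k$ be even and large in terms of $\varepsilon$. If $m$ is prime, or if $k-3$ is prime, then $P_{k,m}\ne0$ whenever $m\le e^{(1/2-\varepsilon)k}$.*

In Section 4 we pass from one index to several.

**Theorem 1.4.** *There is an absolute constant $C$ with the following property. Let $M\ge2$ and let $m_1,\dots,m_r$ be distinct integers in $[1,M]$. If*
$$k\ge C(r\log M)^4, \tag{1.4}$$
*then $P_{k,m_1},\dots,P_{k,m_r}$ are linearly independent. Equivalently, the coefficients of index $m_1,\dots,m_r$ of a cusp form of weight $k$ can be prescribed arbitrarily.*

The next two theorems, proved in Section 6, concern eigenforms. The first has no restriction on the size of the index.

**Theorem 1.5.** *For every sufficiently large even $k$ there is an eigenform $g$ of weight $k$ such that, for all $X\ge1$,*
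$$\#\{m\le X: a_m(g)=0\}\ll\frac{(\log k)^3}{k}\,X. \tag{1.5}$$
*In particular the same bound holds for the number of $m\le X$ with $P_{k,m}=0$.*

**Theorem 1.6.** *There is an absolute constant $c>0$ such that, if $2\le m\le e^{c\sqrt k}$, then at least $ck/\log m$ eigenforms $g$ of weight $k$ satisfy $a_m(g)\ne0$.*

Serre [Se81] proved that the non-zero coefficients of each eigenform have positive density. Calegari and Talebizadeh Sardari [CS21] studied the equation $a_p(g)=0$ for a fixed prime $p$ and varying weight.

In Section 7 we apply the method in half-integral weight.

**Theorem 1.7.** *Let $\kappa$ be a sufficiently large integer and $D$ a fundamental discriminant with*
$$0<(-1)^\kappa D\le e^{2\sqrt\kappa/5}.$$
*Then some eigenform $g$ of weight $2\kappa$ has a non-zero central value $L(g\otimes\chi_D,\kappa)$.*

The sign condition is necessary, since otherwise all these values vanish by the functional equation. The family has only about $\kappa/6$ members, while the conductor may be exponential in $\sqrt\kappa$.

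We end this introduction with an example and a remark. For $k=24$ and $t=1$ the admissible primes are $5,7,11,13,17,19$. The Hecke operator $T_2$ on $S_{24}$ has characteristic polynomial $X^2-1080X-20468736$. The congruences of Section 2 predict that $2\sigma_{21}(2)$ is a root modulo each of these primes, and it is:

| $\ell$ | 5 | 7 | 11 | 13 | 17 | 19 |
|---|---|---|---|---|---|---|
| roots mod $\ell$ | 1, 4 | 4, 5 | 6, 7 | 2, 12 | 11, 15 | 17, 18 |
| $2\sigma_{21}(2)$ mod $\ell$ | 1 | 4 | 6 | 12 | 15 | 18 |

The primes $5,11,17$ are $(24,1)$-good and $7$ is $(24,2)$-good. Hence $P_{24,m}=0$ would force $6545\mid m\sigma(m)$.

We do not prove Lehmer's conjecture, nor the non-vanishing of $P_{k,m}$ for all $m$ in any fixed weight. No finite set of congruences can do that: for every modulus there are infinitely many primes $p$ such that $a_p$ is divisible by that modulus on all integral forms in $S_k$ [Se76].

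## 2. Ramanujan congruences in every weight

Let $\theta=q\,d/dq$. If $g$ and $E$ are modular forms of weights $w$ and $w'$ on the same group, their first Rankin–Cohen bracket
$$w\,g\,\theta E-w'E\,\theta g \tag{2.1}$$
is a cusp form of weight $w+w'+2$. This also holds for half-integral $w$ [Co75].

For even $w\ge4$ let
$$G_w=-\frac{B_w}{2w}+\sum_{n\ge1}\sigma_{w-1}(n)q^n\in M_w,$$
and let $E_w$ be the multiple of $G_w$ with constant term $1$. For $\ell\ge5$, the theorems of Kummer and von Staudt show that $G_w$ is $\ell$-integral when $\ell-1\nmid w$, and that $E_{\ell-1}\equiv1\pmod\ell$.

The following lemma is a standard consequence of the theory of Serre and Swinnerton-Dyer [Se73, Sw73]. We include the short proof.

**Lemma 2.1.** *Let $\ell$ be $(k,t)$-admissible. There is a form $F\in S_k$ with $\ell$-integral rational coefficients such that*
$$a_n(F)\equiv n^t\sigma_{k-1-2t}(n)\pmod\ell\qquad(n\ge1). \tag{2.2}$$

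*Proof.* For an $\ell$-integral form $g\in M_w$ put
$$\partial g=w\,g\,\theta E_{\ell-1}-(\ell-1)E_{\ell-1}\,\theta g.$$
This is an $\ell$-integral cusp form of weight $w+\ell+1$. Since $E_{\ell-1}\equiv1$ and $\theta E_{\ell-1}\equiv0$, we have $\partial g\equiv\theta g\pmod\ell$.

Take $w=k-t(\ell+1)$. By (i), $w$ is even and at least $4$. Also $w\equiv k-2t\pmod{\ell-1}$, so $G_w$ is $\ell$-integral by (ii). Then $F=\partial^tG_w$ lies in $S_k$, and $a_n(F)\equiv n^t\sigma_{w-1}(n)$. The exponents $w-1$ and $k-1-2t$ are positive and congruent modulo $\ell-1$, which gives (2.2). ∎

*Example 2.1.* Take $k=12$, $t=1$ and $\ell=7$. Then $\partial G_4=-\frac{72}{5}\Delta$ and $-\frac{72}5\equiv1\pmod7$. We recover Ramanujan's congruence $\tau(n)\equiv n\sigma_3(n)\pmod7$.

**Lemma 2.2.** *Let $b\ge1$ be prime to $\ell-1$, and let $\ell\nmid m$. Then $\ell\mid\sigma_b(m)$ if and only if $\ell\mid\sigma(m)$.*

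*Proof.* By multiplicativity we may take $m=p^e$. The map $y\mapsto y^b$ is an automorphism of $\mathbb F_\ell^\times$. If $p\equiv1\pmod\ell$, both sums are congruent to $e+1$. Otherwise $p^b\not\equiv1$, and
$$\ell\mid\sigma_b(p^e)\iff p^{b(e+1)}\equiv1\iff p^{e+1}\equiv1\iff\ell\mid\sigma(p^e).\qquad∎$$

*Proof of Theorem 1.1.* By (1.2), the form $F$ of Lemma 2.1 has $a_m(F)=0$. The first assertion follows from (2.2), and the second then follows from Lemma 2.2. ∎

## 3. Improvement of a result due to Rankin

Rankin's theorem reads as follows [Ra80].

**Theorem 3.1 [Rankin].** *There is a constant $B>0$ such that $P_{k,m}\neq0$ whenever $k$ is large and $m\le k^2\exp(-B\log k/\log\log k)$.*

His proof estimates the Kloosterman–Bessel series for $a_m(P_{k,m})$. We do not use that series. Instead we need a value of $t$ with many good primes. The choice $t=1$ is poor when $k-3$ has many small prime factors, so we average over $t$.

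We use the Brun–Titchmarsh inequality [MV73]: for $y>d$ and $\gcd(u,d)=1$,
$$\#\{\ell\le y:\ell\equiv u \ (\mathrm{mod}\ d)\}\le\frac{2y}{\varphi(d)\log(y/d)}. \tag{3.1}$$
Put
$$A=\lceil20\log\log\log k\rceil,\qquad x=\frac{k-4}{A}-1. \tag{3.2}$$

**Lemma 3.2.** *For large $k$ there is an integer $t$ with $1\le t\le A$ such that*
$$\sum_{\substack{\ell\le x\\ \ell\ (k,t)\text{-good}}}\log\ell\ \ge\ \frac x4. \tag{3.3}$$

*Proof.* For $1\le t\le A$ let $b_t=k-1-2t$, which is odd, and put
$$S(t)=\sum_{p\mid b_t}\frac1{p-1}.$$
An odd prime $p$ divides at most $A/p+1$ of the $b_t$. With $\Pi=b_1\cdots b_A$ we get
$$\sum_{t=1}^AS(t)\le A\sum_{p\ge3}\frac1{p(p-1)}+\sum_{p\mid\Pi}\frac1{p-1}.$$
The first sum on the right is at most $\sum_{n\ge1}\frac1{2n(2n+1)}=1-\log2$.

The odd integer $\Pi\le k^A$ has at most $A\log k$ prime factors. Those exceeding $A\log k$ contribute $O(1)$ to the second sum. By Mertens' theorem the others contribute at most $\log\log\log k+O(1)$. So for some $t\le A$ and large $k$,
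$$S(t)\le1-\log2+\tfrac1{20}+o(1)\le0.36.$$

Fix this $t$. Every prime $\ell\le x$ satisfies condition (i). We bound the sum of $\log\ell$ over the primes $\ell\le x$ that fail (ii) or (iii).

At most $2\sqrt k$ primes fail (ii), and they contribute $o(x)$.

A prime that fails (iii) is congruent to $1$ modulo some $p\mid b_t$. By (3.1), each $p\le(\log k)^3$ accounts for at most $(2+o(1))x/(p-1)$, uniformly in $p$. These $p$ therefore contribute at most $(0.72+o(1))x$ in all. There are at most $\log k$ larger $p$, and each accounts for at most $(x/p)\log x\le x/(\log k)^2$. They contribute $o(x)$ in all.

By the prime number theorem, the left side of (3.3) is at least $(0.28-o(1))x$. ∎

*Proof of Theorem 1.2.* Suppose that $P_{k,m}=0$. By Theorem 1.1 and Lemma 3.2,
$$\log\bigl(m\sigma(m)\bigr)\ge x/4.$$
On the other hand, $\sigma(m)\le m(1+\log m)$. If (1.3) holds, then $\log m\le(\frac1{10}+o(1))x$ by (3.2). Hence $\log(m\sigma(m))\le(\frac15+o(1))x$, a contradiction for large $k$. ∎

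*Proof of Theorem 1.3.* Suppose first that $P_{k,p}=0$ with $p$ prime. Consider the primes $\ell\ne p$ with $5\le\ell\le k/2-3$. All but $O(\sqrt k)$ of them are both $(k,1)$-admissible and $(k,2)$-admissible. For those, Theorem 1.1 gives
$$p^{k-3}\equiv p^{k-5}\equiv-1\pmod\ell.$$
So $p^2\equiv1$, and since $k-3$ is odd, $p\equiv-1\pmod\ell$. Therefore $\log(p+1)\ge(\frac12-o(1))k$.

Suppose next that $k-3$ is prime and $P_{k,m}=0$. Then all but $O(\sqrt k)$ primes $\ell\le k-5$ are $(k,1)$-good. Hence $\log(m\sigma(m))\ge(1-o(1))k$, and so $\log m\ge(\frac12-o(1))k$. ∎

## 4. Linear independence via a determinant of divisor sums

In Section 3 the obstruction to vanishing was the integer $m\sigma(m)$. For several indices we replace it by a determinant, which must be non-zero and not too large.

Keep the notation of Theorem 1.4. Let $B$ be the least odd integer greater than $3+4r\log M/\log2$, and put
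$$\mathcal D=\det\Bigl(m_i^{\,r-1-u}\,\sigma_{B+2u}(m_i)\Bigr)_{1\le i\le r,\ 0\le u\le r-1}. \tag{4.1}$$

**Lemma 4.1.** *The integer $\mathcal D$ is non-zero, and $\log|\mathcal D|\ll(r\log M)^2$.*

*Proof.* For $b\ge3$ we have $1\le\sigma_b(m)/m^b\le\zeta(b)\le1+2^{1-b}$. So the entries of (4.1) are
$$m_i^{B+r-1}\cdot m_i^u(1+\epsilon_{iu}),\qquad0\le\epsilon_{iu}\le2^{1-B}.$$
Each is at most $2M^{B+2r}$. Since $B\ll r\log M$, the upper bound follows.

Suppose that $\mathcal D=0$. Then there are real numbers $c_i$ with $\max|c_i|=|c_{i_0}|=1$ and
$$\sum_ic_i\,m_i^u(1+\epsilon_{iu})=0\qquad(0\le u\le r-1). \tag{4.2}$$
Consider the Lagrange polynomial
$$\prod_{i\ne i_0}\frac{X-m_i}{m_{i_0}-m_i}=\sum_{u=0}^{r-1}\lambda_uX^u.$$
Its denominators are non-zero integers, so $\sum|\lambda_u|\le(2M)^{r-1}$. Multiplying (4.2) by $\lambda_u$ and summing over $u$ gives
$$c_{i_0}=-\sum_u\lambda_u\sum_ic_i\,m_i^u\epsilon_{iu}.$$
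Hence
$$1\le(2M)^{r-1}\cdot rM^{r-1}2^{1-B}\le M^{4r}2^{1-B}<1,$$
which is absurd. ∎

*Proof of Theorem 1.4.* By Lemma 4.1 and Chebyshev's estimates, there is a prime $\ell$ with
$$B+2r<\ell\ll(r\log M)^2,\qquad\ell\nmid m_1\cdots m_r\,\mathcal D.$$
If $C$ is large enough, then (1.4) implies $k\ge\ell^2+3$.

Both $k-1$ and $B$ are odd, so we can choose $t^*$ with $1\le t^*\le(\ell-1)/2$ and
$$k-1-2t^*\equiv B+2r-2\pmod{\ell-1}.$$
For $0\le u\le r-1$ put $t_u=t^*+r-1-u$. Then $k-1-2t_u\equiv B+2u\pmod{\ell-1}$.

The prime $\ell$ is $(k,t_u)$-admissible for every $u$. Condition (i) holds because $t_u\le\ell-1$ and $k\ge\ell^2+3$. Condition (ii) holds because $k-2t_u$ is congruent to $B+2u+1$, which lies strictly between $0$ and $\ell-1$.

Lemma 2.1 therefore gives forms $F_0,\dots,F_{r-1}\in S_k$ with
$$a_{m_i}(F_u)\equiv m_i^{t^*}\cdot m_i^{\,r-1-u}\sigma_{B+2u}(m_i)\pmod\ell.$$
Thus
$$\det\bigl(a_{m_i}(F_u)\bigr)\equiv(m_1\cdots m_r)^{t^*}\mathcal D\not\equiv0\pmod\ell.$$
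The linear forms $a_{m_1},\dots,a_{m_r}$ are therefore independent on $S_k$. ∎

## 5. Specializations and the powers of the Euler product

We first make precise the relation with the coefficients in (1.1).

**Proposition 5.1.** *Let $n\ge r\ge1$. Then $f_{n-r}(24r)\ne0$ if and only if the series $P_{12r,1},\dots,P_{12r,r-1},P_{12r,n}$ are linearly independent.*

*Proof.* The space $S_{12r}$ has dimension $r$, and the common kernel of $a_1,\dots,a_{r-1}$ is spanned by $\Delta^r$. So the $r$ linear forms $a_1,\dots,a_{r-1},a_n$ are independent if and only if $a_n(\Delta^r)\ne0$. Finally, $a_n(\Delta^r)=f_{n-r}(24r)$. ∎

The theorems of Kostant and Han thus give the independence of a maximal number of Poincaré series with small indices. Theorem 1.4 treats fewer series with far larger indices. It does not reach the maximal case, but it gives the following.

**Corollary 5.2** [indices $1,\dots,r-1,n$ in Theorem 1.4]. *Let $n\ge\max(r,2)$ and $k\ge C(r\log n)^4$. Then $a_n(\Delta^rg)\ne0$ for some $g\in M_{k-12r}$.*

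*Proof.* Choose $F\in S_k$ with $a_1(F)=\dots=a_{r-1}(F)=0$ and $a_n(F)=1$, and put $g=F/\Delta^r$. ∎

**Corollary 5.3** [negative powers]. *Let $j$ be the modular invariant, $Q$ a non-zero polynomial of degree $d$, and $r\ge1$. The principal part of $Q(j)/\Delta^r$ has $\gg r^{1/4}/\log(r+d+1)$ non-zero terms.*

*Proof.* Write $Q(j)/\Delta^r=\sum b(n)q^n$. It has a pole of order $r+d$. For $g\in S_{12r+2}$ the product $gQ(j)/\Delta^r$ has weight $2$, so its constant term vanishes by the residue theorem. Hence $\sum_{m=1}^{r+d}b(-m)a_m=0$ on $S_{12r+2}$. Apply Theorem 1.4 with $M=r+d+1$. ∎

**Corollary 5.4** [arbitrary level]. *Theorems 1.2, 1.3 and 1.4 hold for the Poincaré series of $\Gamma_0(N)$ at the cusp $\infty$, uniformly in $N$.*

*Proof.* Formula (1.2) holds for $\Gamma_0(N)$, and $S_k\subset S_k(\Gamma_0(N))$. ∎

**Corollary 5.5** [one Galois orbit]. *Suppose that $k$ is large and that the eigenforms of weight $k$ are all Galois conjugate, as Maeda's conjecture predicts. Then every eigenform $g$ of weight $k$ has $a_m(g)\ne0$ throughout the range (1.3).*

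*Proof.* If $a_m$ vanishes on one eigenform, it vanishes on all its conjugates, hence on $S_k$. ∎

## 6. Lehmer's problem for Hecke eigenforms

Thorner's effective Sato–Tate theorem [Th21, Theorem 1.1], applied to intervals shrinking to the angle $\pi/2$, gives the following bound.

**Theorem 6.1 [Thorner].** *For every eigenform $g$ of weight $k$ and every $y\ge3$,*
$$\#\{p\le y:a_p(g)=0\}\ll\frac{y\log(k\log y)}{(\log y)^{3/2}}.$$

*Proof of Theorem 1.5.* By Lemma 3.2 there are $t$ and a $(k,t)$-good prime $\ell$ with $x/8<\ell\le x$.

Let $F$ be the form of Lemma 2.1. Its reduction modulo $\ell$ is non-zero. By (2.2) it is an eigenvector of every $T_n$ with $\ell\nmid n$, with eigenvalue $n^t\sigma_{k-1-2t}(n)$. The Deligne–Serre lemma [DS74, Lemme 6.11] gives an eigenform $g$ of weight $k$ whose eigenvalues are congruent to these modulo a prime above $\ell$. By Lemma 2.2,
$$p\ne\ell\ \text{ and }\ a_{p^e}(g)=0\quad\Longrightarrow\quad\ell\mid\sigma(p^e). \tag{6.1}$$

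The coefficients of $g$ are multiplicative. So the left side of (1.5) is at most $X(1/\ell+\Sigma)$, where $\Sigma$ is the sum of $p^{-e}$ over the prime powers with $p\ne\ell$ and $a_{p^e}(g)=0$. We split $\Sigma$ into four parts. Put $Y=\exp(k^3)$ and $e_0=2\log\ell/\log2$.

(a) *Terms with $e=1$ and $p\le Y$.* Here $p\equiv-1\pmod\ell$ by (6.1). The primes $p\le\ell^2$ contribute $O(\log\ell/\ell)$. By (3.1) and partial summation, the others contribute $O(\log\log Y/\ell)$. The total is $O(\log k/\ell)$.

(b) *Terms with $e=1$ and $p>Y$.* By Theorem 6.1 and partial summation, these contribute
$$\ll\int_{k^3}^\infty\frac{\log(ku)}{u^{3/2}}\,du\ll\frac{\log k}{k^{3/2}}.$$

(c) *Terms with $2\le e\le e_0$.* For each $e$, (6.1) confines $p$ to at most $e$ residue classes modulo $\ell$. It also gives $p^e>\sigma(p^e)/2\ge\ell/2$. Each class therefore contributes at most $2/\ell+\sum_{n\ge1}(n\ell)^{-2}\ll1/\ell$. The total is $O((\log\ell)^2/\ell)$.

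(d) *Terms with $e>e_0$.* These contribute $O(2^{-e_0})=O(\ell^{-2})$.

Hence $1/\ell+\Sigma\ll(\log k)^2/\ell$. Since $\ell\gg k/\log\log\log k$, this proves (1.5). The last assertion follows from (1.2). ∎

To prove Theorem 1.6 we count the congruences with multiplicity. Let $\ell\ge5$, and let $\widetilde M_w\subset\mathbb F_\ell[[q]]$ be the reduction of the $\ell$-integral forms in $M_w$, with $\widetilde M_w=0$ for $w<0$. Multiplication by $E_{\ell-1}$ shows that $\widetilde M_{w-\ell+1}\subset\widetilde M_w$. The operators $T_n$ with $\ell\nmid n$ act on the quotient $W_w=\widetilde M_w/\widetilde M_{w-\ell+1}$. We use the following result [Ro80, Se96].

**Theorem 6.2 [Robert].** *Multiplication by $E_{\ell+1}$ induces an injection $W_w\to W_{w+\ell+1}$. For $\ell\nmid n$ and $g\in W_w$, it satisfies $T_n(E_{\ell+1}g)=nE_{\ell+1}T_ng$.*

*Proof of Theorem 1.6.* We first choose $\ell$. Applying (3.1) for $p\le\sqrt y$, and a trivial bound for larger $p$, we get
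$$\sum_{y<\ell\le2y}\ \sum_{p\mid\ell-1}\frac1p\ll\frac y{\log y}.$$
So there is an absolute $c_0>0$ such that, for large $y$, at least half of the primes in $(y,2y]$ satisfy $\varphi(\ell-1)\ge c_0\ell$. Their product exceeds $e^{y/3}$.

Take $y=\max(y_0,10\log m)$, where $y_0$ is a large constant. Since $m\sigma(m)\le m^3$, one of these primes does not divide $m\sigma(m)$. Call it $\ell$. Then $\ell\ll\log m$, and $\ell^2\le k$ if $c$ is small enough.

There are $\varphi(\ell-1)-2$ even integers $h$ with $4\le h\le\ell-3$ and $\gcd(h-1,\ell-1)=1$. For each of them $G_h$ is non-zero in $W_h=\widetilde M_h$. By Theorem 6.2, for every $t\ge0$ the operator $T_m$ has the eigenvalue $m^t\sigma_{h-1}(m)$ on $W_{h+t(\ell+1)}$. This eigenvalue is non-zero by Lemma 2.2.

For a given $h$, the weights $w=h+t(\ell+1)$ with $w\equiv k\pmod{\ell-1}$ form a progression of difference $(\ell^2-1)/2$. Its first term is smaller than this difference, so at least $\lfloor2k/\ell^2\rfloor\ge k/\ell^2$ of its terms are at most $k$. Different values of $h$ give different weights, because $w\equiv h\pmod{\ell+1}$.

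All these spaces $W_w$ are successive quotients in the filtration
$$\widetilde M_k\supset\widetilde M_{k-(\ell-1)}\supset\widetilde M_{k-2(\ell-1)}\supset\cdots.$$
So the characteristic polynomial of $T_m$ on $M_k$ has at least $(c_0\ell-2)k/\ell^2$ non-zero roots modulo $\ell$, counted with multiplicity. It has at least as many non-zero complex roots. One of them belongs to $G_k$, and the others are coefficients $a_m(g)$ of eigenforms. If $y_0$ is large, their number is $\gg k/\ell\gg k/\log m$. ∎

## 7. Central values of quadratic twists

The idea of detecting non-zero $L$-values through a congruence with an Eisenstein series goes back to Mazur [Ma79]. As in Section 3, we use many such congruences at once.

Let $M^+_{\kappa+1/2}$ be the space of modular forms of weight $\kappa+\frac12$ on $\Gamma_0(4)$ whose $n$-th coefficient vanishes unless $(-1)^\kappa n\equiv0,1\pmod4$. Let $S^+_{\kappa+1/2}$ be its cuspidal subspace. We use two known results.

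**Theorem 7.1 [Kohnen, Kohnen–Zagier].** *The space $S^+_{\kappa+1/2}$ has a basis $(g^*)$ indexed by the eigenforms $g$ of weight $2\kappa$, with the following property. For every fundamental discriminant $D$ with $(-1)^\kappa D>0$, we have $a_{|D|}(g^*)=0$ if and only if $L(g\otimes\chi_D,\kappa)=0$.*

See [Ko80] and [KZ81, Theorem 1].

**Theorem 7.2 [Cohen].** *There are forms with integer coefficients*
$$H_2=1-10q-70q^4-48q^5-\cdots\in M^+_{5/2},\qquad H_3=1+56q^3+126q^4+\cdots\in M^+_{7/2},$$
*such that, for fundamental discriminants $D$,*
$$a_D(H_2)=120\,L(-1,\chi_D)\quad(D>0),\qquad a_{|D|}(H_3)=-252\,L(-2,\chi_D)\quad(D<0).$$

See [Co75].

*Proof of Theorem 1.7.* Let $h\in\{2,3\}$ have the same parity as $\kappa$, and put $N=|D|\,a_{|D|}(H_h)$. The functional equation gives
$$|L(1-h,\chi_D)|=2\,(h-1)!\,(2\pi)^{-h}|D|^{h-1/2}L(h,\chi_D).$$
So $N$ is a non-zero integer, and $|N|\ll|D|^{7/2}$.

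Suppose that all the central values vanish. By Theorem 7.1, the linear form $a_{|D|}$ vanishes on $S^+_{\kappa+1/2}$.

Let $5\le\ell\le\sqrt{2\kappa-5}$, and put $E(z)=E_{\ell-1}(4z)$. This is a form on $\Gamma_0(4)$ that is congruent to $1$ modulo $\ell$ and involves only powers of $q^4$. Hence the bracket (2.1) with $E$ sends an $\ell$-integral form $G\in M^+_{w+1/2}$ to an $\ell$-integral form in $S^+_{w+\ell+1+1/2}$ that is congruent to $\theta G$.

Choose $t$ with $1\le t\le(\ell-1)/2$ and $h+2t\equiv\kappa\pmod{\ell-1}$. Then
$$h+t(\ell+1)\le3+\frac{\ell^2-1}2\le\kappa,$$
and $\kappa-h-t(\ell+1)$ is a multiple of $\ell-1$. Apply the bracket $t$ times to $H_h$, and multiply by a suitable power of $E$. This gives a form in $S^+_{\kappa+1/2}$ congruent to $\theta^tH_h$ modulo $\ell$. Its coefficient of index $|D|$ is zero, so $\ell\mid N$.

As this holds for every such $\ell$, the prime number theorem gives
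$$\tfrac72\log|D|+O(1)\ge(1-o(1))\sqrt{2\kappa}.$$
Since $2\sqrt2/7>2/5$, this contradicts the hypothesis on $D$ when $\kappa$ is large. ∎
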